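# Exact minimax risk on a random design: a reduction to white noise for arbitrary classes and covariances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation under integrated squared loss from independent observations. We prove that the risk function of any estimator in the Gaussian white noise model can be reproduced in random design regression, and conversely, with slightly more observations and up to a third-order remainder. Consequently, the two minimax risks are asymptotically equal, constant included, for every design and every bounded, equicontinuous, star-shaped class. No smoothness threshold is needed, so the result covers classes for which Le Cam equivalence fails. A similar statement holds in density estimation. For sparse regression on a Gaussian design, we obtain the minimax risk for every covariance matrix whenever this risk is small compared with the noise variance. When $k\log(ep/k)=o(n)$, one estimator attains it asymptotically without knowing the covariance.

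## 1 Introduction

### 1.1 Regression model

We observe $n$ independent copies of $(X,Y)$, where
$$Y=\theta(X)+\epsilon,\qquad X\sim\mu,\qquad \epsilon\sim\mathcal N(0,\sigma^2),\tag{1}$$
and $\epsilon$ is independent of $X$. The function $\theta$ belongs to a class $\Theta\subset L^2(\mu)$, and the loss is $\|\widehat\theta-\theta\|^2$ in $L^2(\mu)$. The *Gaussian design* is the case $\mu=\mathcal N(0,\Sigma)$ with $\theta$ linear, so that $\|\theta\|^2=\theta^*\Sigma\theta$.

In the associated *white noise model* one observes $\theta+\sigma Z/\sqrt n$, where $Z$ is the isonormal process on $L^2(\mu)$. We write $R_{\rm reg}(n)$ and $R_{\mathcal W}(n)$ for the two minimax risks over $\Theta$.

### 1.2 Sparse regression with an arbitrary covariance

Verzelen [21] proved oracle inequalities on a Gaussian design that hold for all $\Sigma$. They give the rate $\sigma^2k\log(ep/k)/n$ over the set $\Theta[k,p]$ of $k$-sparse vectors. He showed that this rate is optimal under a restricted isometry condition and for some stationary covariances, and that it is not optimal for all $\Sigma$. He left open the minimax rate for a general $\Sigma$, and observed that his estimator may fail to adapt to $\Sigma$.

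Later work treats designs satisfying eigenvalue conditions [18], best-case and worst-case designs [22], and the exact constant for $\Sigma=I$ [10].

### 1.3 Reduction to white noise

The underlying question is whether results from the white noise model, such as the model selection theory of Birgé and Massart [2], remain true on a random design. Two general tools are available.

Entropy methods [1, 14, 16, 23] apply to very general classes, but lose constant factors.

Le Cam equivalence preserves constants. It holds for regression [3, 4, 20] and density estimation [17] when the smoothness exceeds half the dimension, and in dimension one it fails at smoothness $1/2$ [5]. Below the threshold, exact constants have been obtained class by class, for instance for ellipsoids [9] and for Besov balls on a regular grid [8].

We show that, for the natural quadratic loss, constants are preserved with no smoothness threshold. Theorem 3.1 transfers whole risk functions, hence oracle inequalities, from one experiment to another. Theorem 4.1 deduces the equality of minimax risks for compact classes. Theorems 4.4 and 4.6 answer the two questions of Section 1.2 in the regime where prediction is consistent.

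The proof exchanges observations one at a time inside a mutual information. This Lindeberg device comes from work on universality in Bayesian inference [12, 13, 15]. The closest recent results are the Gaussian comparison theorems of Zou and Reeves [25, 26]. Reading a Bayes risk as an increment of information is also classical [11, 19, 23]. What we add is an error bound that is evaluated under the posterior and holds for every prior. It can therefore be controlled by a preliminary estimator and turned into a frequentist statement.

### 1.4 Organization and notation

Section 2 describes the construction. Section 3 states the transfer theorem, and Section 4 its minimax consequences. Section 5 discusses their limits. Proofs are in Section 6 and the Appendix.

The letters $L$ and $c$ denote positive universal constants that may change from line to line. All priors have finite support. A set is *star-shaped* if it contains the segments joining one of its points to all the others. Classes have at least two elements. In Section 2 and in the proofs we take $\sigma=1$, which amounts to rescaling $\theta$.

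## 2 Estimation procedure

Let $\Theta$ be a subset of a separable Hilbert space $\mathcal H$. An *experiment* $\mathcal P$ is a family of mutually absolutely continuous laws with densities $(p_\theta)_{\theta\in\Theta}$. The white noise experiment $\mathcal W$ consists in observing $\theta+Z$. By sufficiency, $n$ observations of $\mathcal W$ amount to $\theta+Z/\sqrt n$, and this also defines $R_{\mathcal W}(n)$ for real $n>0$.

For $n$ observations and the loss $\|\widehat\theta-\theta\|^2$, we write $R_{\mathcal P}(n)$ for the minimax risk and $M_{\mathcal P}(n,\pi)$ for the Bayes risk under a prior $\pi$. Set $h^2(\theta,\theta')=\int(\sqrt{p_\theta}-\sqrt{p_{\theta'}})^2$ and define the *defect*
$$e_{\mathcal P}(\theta,\theta')=\Big|4h^2(\theta,\theta')-\|\theta-\theta'\|^2\Big|+\int\big(\sqrt{p_\theta}-\sqrt{p_{\theta'}}\big)^2\Big|\log\frac{p_\theta}{p_{\theta'}}\Big| .\tag{2}$$
In regular models the defect is of third order in $\theta-\theta'$.

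Our estimators are specified by a target risk function $b$. We minimize $\sup_\theta[\mathbb E_\theta\|\widetilde\theta-\theta\|^2-b(\theta)]$ over all estimators $\widetilde\theta$. The following form of the minimax theorem tells us when the minimum is nonpositive.

**Lemma 2.1.** *Consider an experiment and a loss $\ell(\theta,a)$. Assume either that $\ell(\theta,a)=\|a-\theta\|^2$ on $\mathcal H$, or that $\ell(\theta,\cdot)$ is nonnegative, convex and continuous on a compact convex subset of a Euclidean space. Let $b$ be a finite function. If the Bayes risk of every prior $\pi$ is at most $\int b\,d\pi$, then some estimator has risk at most $b(\theta)$ at every $\theta$.*

In particular $R_{\mathcal P}(n)=\sup_\pi M_{\mathcal P}(n,\pi)$, and it remains to compare Bayes risks. The idea is that the information brought by one more observation is about half the current posterior variance, whichever experiment it comes from. Here $I$ denotes mutual information.

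**Lemma 2.2.** *Let $\theta,\theta'$ be independent draws from a prior, and let $U$ have density $p_\theta$ given $\theta$. Then*
$$\Big|I(\theta;U)-\tfrac14\mathbb E\|\theta-\theta'\|^2\Big|\le L\,\mathbb E\,e_{\mathcal P}(\theta,\theta').$$

Now let $\mathcal P$ and $\mathcal Q$ be two experiments on $\Theta$, and fix $n_0\ge0$. Draw $\theta\sim\pi$ and then, independently given $\theta$, a sequence of observations from each experiment. Let $\mathcal D_{t,s}$ consist of the first $n_0+t$ observations of $\mathcal P$ and the first $s$ observations of $\mathcal Q$. Let $\theta'_{t,s}$ be a draw from the posterior given $\mathcal D_{t,s}$.

**Proposition 2.3.** *For $1\le m\le n$,*
$$M_{\mathcal P}(n_0+n+m,\pi)\le M_{\mathcal Q}(n,\pi)+L\frac nm\,\bar e,\qquad \bar e=\max_{t+s\le n+m}\mathbb E\,(e_{\mathcal P}+e_{\mathcal Q})(\theta,\theta'_{t,s}).$$

The first $n_0$ observations localize the posterior, which makes $\bar e$ small.

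## 3 Oracle inequalities

We use the following assumption.

$(\mathbb H_\rho)$: there are a measurable space $\mathcal A$ and a function $\rho:\Theta\times\mathcal A\to[0,\infty)$, measurable in its second argument, such that $(e_{\mathcal P}+e_{\mathcal Q})(\theta,\theta')\le\rho(\theta,a)+\rho(\theta',a)$ for all $\theta,\theta',a$.

**Theorem 3.1.** *Assume $(\mathbb H_\rho)$ and let $1\le m\le n$. Let $\widehat\theta$ be any estimator based on $n$ observations of $\mathcal Q$. Let $\check\theta$ be any $\mathcal A$-valued statistic based on $n_0$ observations of $\mathcal P$. There is an estimator $\widetilde\theta$, based on $n_0+n+m$ observations of $\mathcal P$, such that for every $\theta\in\Theta$,*
$$\mathbb E_\theta\|\widetilde\theta-\theta\|^2\le\mathbb E_\theta\|\widehat\theta-\theta\|^2+L\frac nm\,\mathbb E_\theta\,\rho(\theta,\check\theta).$$

**Corollary 3.2.** *Let $\mu$ and $\Theta\subset L^2(\mu)$ be arbitrary. Let $\mathcal P$ and $\mathcal Q$ be the regression model (1) and the white noise model, in either order. Then Theorem 3.1 holds with $\mathcal A=L^2(\mu)$ and*
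$$\rho(\theta,a)=L\int\min\Big(|\theta-a|^2,\ \frac{|\theta-a|^3}{\sigma}\Big)d\mu .$$

**Comments.**

- The inequality holds at each $\theta$, with leading constant one. Any oracle inequality or adaptive bound proved in white noise therefore has a counterpart on a random design.
- The preliminary estimator $\check\theta$ need not be sharp. Only its third-order risk enters the bound.
- The constant $L$ does not depend on the class, the design or the dimension.

## 4 Minimax risks and adaptivity

### 4.1 Compact classes

We make two assumptions.

$(\mathbb H_{\rm loc})$: the set $\Theta$ is totally bounded and $e_{\mathcal P}$ is bounded. The ratio $e_{\mathcal P}(\theta,\theta')/\|\theta-\theta'\|^2$ tends uniformly to $0$ as $\|\theta-\theta'\|\to0$. For each $r>0$, $h$ is bounded away from zero on $\{\|\theta-\theta'\|\ge r\}$.

$(\mathbb H_{\rm dbl})$: there is $K$ such that $0<R_{\mathcal W}(n)\le K R_{\mathcal W}(2n)$ for all $n\geq1$.

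The second assumption holds if $\Theta$ is star-shaped, or if $R_{\mathcal W}(n)$ is of order $n^{-\beta}$.

**Theorem 4.1.** *Under $(\mathbb H_{\rm loc})$ and $(\mathbb H_{\rm dbl})$, for every $\varepsilon\in(0,1)$,*
$$R_{\mathcal P}(\lceil(1+\varepsilon)n\rceil)\le(1+o(1))R_{\mathcal W}(n),\qquad R_{\mathcal W}(\lceil(1+\varepsilon)n\rceil)\le(1+o(1))R_{\mathcal P}(n).$$
*If moreover $\Theta$ is star-shaped, or $R_{\mathcal W}(n)\sim Cn^{-\beta}$, then $R_{\mathcal P}(n)/R_{\mathcal W}(n)\to1$.*

**Corollary 4.2.** *In model (1), let $\mu$ be arbitrary and let $\Theta$ be star-shaped with $R_{\mathcal W}(n)<\infty$. Then $R_{\rm reg}(n)/R_{\mathcal W}(n)\to1$ in each of the following cases.*

*(a) The class $\Theta$ is relatively compact in $L^\infty(\mu)$.*

*(b) For some $q\in(2,3]$, the minimax risks for the loss $\int|\widehat\theta-\theta|^qd\mu$ are $o(R_{\mathcal W}(n))$ in both models.*

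**Corollary 4.3.** *Let $\mathcal F$ be a class of densities with respect to a probability $\lambda$. Assume that $\mathcal F$ is uniformly bounded away from zero and relatively compact in $L^\infty(\lambda)$. Then density estimation satisfies $(\mathbb H_{\rm loc})$ with $\Theta=\{2\sqrt p:p\in\mathcal F\}\subset L^2(\lambda)$. Under $(\mathbb H_{\rm dbl})$, Theorem 4.1 thus applies to the minimax Hellinger risk.*

**Comments.**

- Case (a) contains every bounded, equicontinuous, convex class on a compact metric space. In particular it contains Hölder balls of any positive smoothness, in any dimension.
- Some local condition is necessary. Take $\mu$ uniform on $[0,1]$, $\sigma=1$, $a\geq1$ and $\Theta=\{a\mathbf 1_{[0,t]}:0\le t\le1\}$. With probability at least $1/4$, no design point falls in $[0,1/n]$, so $R_{\rm reg}(n)\ge ca^2/n$ for $n\ge2$. On the other hand, Lemma 6.2 with $D=\log9$ gives $R_{\mathcal W}(n)\le L/n$ for all $a$.

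### 4.2 Gaussian design with an arbitrary covariance

The next result is non-asymptotic and uniform in $p$, $\Sigma$ and $\Theta$. Throughout, $\Sigma$ is nonsingular.

**Theorem 4.4.** *Consider a Gaussian design and a star-shaped set $\Theta\subset\mathbb R^p$, possibly unbounded. If $n\ge8$ and $R_{\mathcal W}(n)\le c\sigma^2$, then*
$$\left|\frac{R_{\rm reg}(n)}{R_{\mathcal W}(n)}-1\right|\le L\left[\Big(\frac{R_{\mathcal W}(n)}{\sigma^2}\Big)^{1/7}+\frac1n\right].$$

Suppose now that $\Theta$ is a finite union of subspaces, that is, a collection of models. Let $\kappa(\Sigma)$ be the minimax risk over $\Sigma^{1/2}\Theta$ in the Gaussian sequence model with unit variance. Call a set *$u$-separated* if its points are at mutual distance at least $u$. Let $D(\Sigma)$ be the logarithm of the largest size of a $u$-separated subset of $\Theta$ contained in a ball of radius $2u$, the maximum being over all $u>0$ and all balls.

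**Corollary 4.5.** *For every $\Sigma$ and every finite union of subspaces, $cD(\Sigma)\le\kappa(\Sigma)\le LD(\Sigma)$. If $D(\Sigma)\le cn$, then*
$$R_{\rm reg}(n)=\frac{\sigma^2\kappa(\Sigma)}{n}\left[1+O\big((\kappa(\Sigma)/n)^{1/7}\big)\right].$$

For $\Theta[k,p]$, a volume bound gives $D(\Sigma)\le\log\binom pk+k\log5$. The corollary therefore covers every covariance matrix when $k\log(ep/k)\le cn$. It also covers larger $k$ when correlation makes $D(\Sigma)$ small. The comparison of $\kappa$ with $D$ is the usual local entropy argument [1, 16].

### 4.3 Adaptivity with respect to the covariance

**Theorem 4.6.** *Let $\Theta\subset\Theta[k,p]$ be compact and star-shaped, and let $\sigma$ be known. Let $L\sqrt{k\log(ep/k)/n}\le\eta\le c$. There is an estimator $\widetilde\theta$, not depending on $\Sigma$, such that for every $\Sigma$,*
$$\sup_{\theta\in\Theta}\mathbb E_\theta\|\widetilde\theta-\theta\|^2\le(1+L\eta^{1/3})R_{\mathcal W}(n)+2\,\mathrm{diam}(\Theta)^2e^{-c\eta^2n}.$$
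*The norm, the diameter and $R_{\mathcal W}$ all refer to the true $\Sigma$.*

Suppose that $k\log(ep/k)=o(n)$, and take $\eta=(k\log(ep/k)/n)^{1/4}$. By (4) below, the last term is $o(R_{\mathcal W}(n))$ whenever $\mathrm{diam}(\Theta)\le\sigma n^\beta$ for a fixed $\beta$. By Theorem 4.4, the maximal risk of $\widetilde\theta$ is then $1+o(1)$ times the minimax risk of a statistician who knows $\Sigma$. This holds uniformly over all such $\Sigma$.

## 5 Discussion and concluding remarks

There is no conflict with the failure of Le Cam equivalence. Our argument compares mutual informations up to an error $o(nR_{\mathcal W}(n))$, which may be unbounded. This is precise enough for the global quadratic risk, but not for tests or smooth functionals.

The results have three limits.

- They reduce a minimax problem to the white noise model, and do not evaluate the white noise constant.
- The estimators come from a minimax theorem. We make no claim about their computational cost.
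- The condition $R_{\mathcal W}(n)=o(\sigma^2)$ cannot be removed from the asymptotic equality. On a subspace of dimension $d$, the two risks are $\sigma^2d/(n-d-1)$ and $\sigma^2d/n$.

## 6 Proofs

### 6.1 Preliminary tools

Suppose that $\Theta$ is star-shaped about $\theta_0$. Then $sR_{\mathcal W}(s)$ is the minimax risk, at unit noise, over $\sqrt s(\Theta-\theta_0)$. These sets increase with $s$, so
$$s\mapsto sR_{\mathcal W}(s)\ \text{ is nondecreasing}.\tag{3}$$
Moreover $\Theta$ contains segments of any length less than $\mathrm{diam}(\Theta)/2$. Le Cam's two-point bound gives
$$R_{\mathcal W}(s)\ge c\min\big(\mathrm{diam}(\Theta)^2,1/s\big).\tag{4}$$

Set $\psi(t)=\min(t^2,|t|^3)$.

**Lemma 6.1.** *We have $e_{\mathcal W}(\theta,\theta')\le L\psi(\|\theta-\theta'\|)$. In model (1), $(e_{\rm reg}+e_{\mathcal W})(\theta,\theta')\le L\int\psi(\theta-\theta')\,d\mu$.*

*Proof.* Consider first $\mathcal N(0,1)$ and $\mathcal N(t,1)$, with densities $p$ and $p'$. Here $4h^2=8(1-e^{-t^2/8})$, which differs from $t^2$ by at most $\min(t^2,t^4/16)\le\psi(t)$.

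Put $\Lambda=\log(p/p')$. Then $(\sqrt p-\sqrt{p'})^2\le(p+p')\min(1,\Lambda^2)$. Under either law, $\Lambda$ is Gaussian with mean $\pm t^2/2$ and variance $t^2$. The second term of (2) is therefore at most $2\min(\mathbb E|\Lambda|,\mathbb E|\Lambda|^3)\le L\psi(t)$.

For $\mathcal W$, apply this with $t=\|\theta-\theta'\|$. For regression, apply it with $t=\theta(x)-\theta'(x)$ and integrate in $x$.

Finally, $g(v)=v^{3/2}/(1+\sqrt v)$ is convex and $\psi(t)/2\le g(t^2)\le\psi(t)$. Jensen's inequality gives $\psi(\|u\|)\le2\int\psi(u)\,d\mu$. ∎

### 6.2 Proofs of Proposition 2.3, Theorem 3.1 and Corollary 3.2

*Proof of Proposition 2.3.* Define
$$F(t,s)=I(\theta;\mathcal D_{t,s}\mid\mathcal D_{0,0}),\qquad V(t,s)=\tfrac12\mathbb E\|\theta-\theta'_{t,s}\|^2.$$
The quantity $V(t,s)$ is the Bayes risk given $\mathcal D_{t,s}$, so it is nonincreasing in $t$ and in $s$.

Apply Lemma 2.2 to the posterior given $\mathcal D_{t,s}$ and use the chain rule. For $t+s<n+m$, both increments
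$$F(t+1,s)-F(t,s)\qquad\text{and}\qquad F(t,s+1)-F(t,s)$$
lie within $L\bar e$ of $V(t,s)/2$. Hence $|F(t+1,s)-F(t,s+1)|\le2L\bar e$. Summing along an antidiagonal gives
$$|F(N,0)-F(0,N)|\le2LN\bar e\qquad(N\le n+m).$$
We use this for $N=n$ and $N=n+m$, together with the monotonicity of $V$:
$$\begin{aligned}\frac m2V(n+m,0)&\le F(n+m,0)-F(n,0)+Lm\bar e\\&\le F(0,n+m)-F(0,n)+L(4n+3m)\bar e\\&\le\frac m2V(0,n)+4L(n+m)\bar e .\end{aligned}$$
Since $V(n+m,0)=M_{\mathcal P}(n_0+n+m,\pi)$ and $V(0,n)\le M_{\mathcal Q}(n,\pi)$, the result follows. ∎

*Proof of Theorem 3.1.* Let $b(\theta)$ be the right-hand side. We may discard the parameters at which $b$ is infinite.

Fix a prior and compute $\check\theta$ from $\mathcal D_{0,0}$. The variables $\theta$ and $\theta'_{t,s}$ have the same conditional law given $\mathcal D_{t,s}$. Hence $(\theta,\check\theta)$ and $(\theta'_{t,s},\check\theta)$ have the same law, and $(\mathbb H_\rho)$ gives $\bar e\le2\,\mathbb E\rho(\theta,\check\theta)$.

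Also, $M_{\mathcal Q}(n,\pi)$ is at most the average risk of $\widehat\theta$. Proposition 2.3 now yields $M_{\mathcal P}(n_0+n+m,\pi)\le\int b\,d\pi$. We conclude by Lemma 2.1. ∎

*Proof of Corollary 3.2.* Combine Lemma 6.1 with $\psi(s+t)\le8\psi(s)+8\psi(t)$. ∎

### 6.3 Proofs of Theorem 4.1 and its corollaries

*Proof of Theorem 4.1.* By Lemma 6.1, $\mathcal W$ also satisfies $(\mathbb H_{\rm loc})$. Let $(\mathcal A,\mathcal B)$ stand for $(\mathcal P,\mathcal W)$ in either order. Fix $\eta>0$. Choose $r>0$ such that $e_{\mathcal P}+e_{\mathcal W}\le\eta\|\theta-\theta'\|^2$ whenever $\|\theta-\theta'\|<r$.

**Localization.** By $(\mathbb H_{\rm loc})$, the laws of $\mathcal A$ are totally bounded in total variation. Moreover, a small enough total variation distance forces $\|\theta-\theta'\|<r/2$.

Take Yatracos' minimum distance estimator $\check\theta$ on a finite net [7, 24]. Its total variation error is at most three times the radius of the net, plus twice the largest deviation of the empirical measure over finitely many fixed sets. By Hoeffding's inequality, there are $C_\eta,c_\eta>0$ such that, with $n_0$ observations,
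$$\sup_\theta\mathbb P_\theta(\|\check\theta-\theta\|\ge r/2)\le C_\eta e^{-c_\eta n_0}.$$

The pairs $(\theta,\check\theta)$ and $(\theta'_{t,s},\check\theta)$ have the same law, so $\mathbb P(\|\theta-\theta'_{t,s}\|\ge r)\le2C_\eta e^{-c_\eta n_0}$. Also $\mathbb E\|\theta-\theta'_{t,s}\|^2\le2R_{\mathcal A}(n_0)$. The defects are bounded. After enlarging $C_\eta$, Proposition 2.3 and Lemma 2.1 give
$$R_{\mathcal A}(n_0+n+m)\le R_{\mathcal B}(n)+L\frac nm\Big[\eta R_{\mathcal A}(n_0)+C_\eta e^{-c_\eta n_0}\Big].\tag{5}$$

**Comparison up to a constant.** By $(\mathbb H_{\rm dbl})$, $R_{\mathcal W}$ decays at most polynomially, so the exponential terms are negligible. Put $q(n)=R_{\mathcal P}(n)/R_{\mathcal W}(n)$, which is finite.

Apply (5) with $\mathcal A=\mathcal P$ and all three sample sizes equal to $j=\lfloor n/3\rfloor$. For large $n$ we have $R_{\mathcal W}(j)\le K^2R_{\mathcal W}(n)$, and hence
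$$q(n)\le K^2+LK^2\eta\,q(j)+o(1).$$
Choosing $\eta$ with $LK^2\eta\le1/2$ shows that $q$ is bounded.

**Exact comparison.** Apply (5) with $n_0=m=\lfloor\varepsilon n/2\rfloor$. In both orders, the remainder is at most $(C\eta+o(1))R_{\mathcal W}(n)$, where $C$ does not depend on $\eta$. As $\eta$ is arbitrary,
$$R_{\mathcal A}(\lceil(1+\varepsilon)n\rceil)\le R_{\mathcal B}(n)+o(R_{\mathcal W}(n)).$$
For $\mathcal A=\mathcal P$, this is the first claim. For $\mathcal A=\mathcal W$, the remainder is absorbed in the left-hand side by $(\mathbb H_{\rm dbl})$.

The last assertion follows by letting $\varepsilon\to0$, using (3) or the assumed equivalent of $R_{\mathcal W}$. ∎

*Proof of Corollaries 4.2 and 4.3.* On a compact subset of $L^\infty$, the sup norm of $\theta-\theta'$ tends uniformly to zero with its $L^2$ norm.

In case (a), Lemma 6.1 gives $e_{\rm reg}\le L\|\theta-\theta'\|_\infty\|\theta-\theta'\|^2$. Since the class is uniformly bounded, $h$ is comparable to $\|\theta-\theta'\|$. Thus $(\mathbb H_{\rm loc})$ holds, and $(\mathbb H_{\rm dbl})$ follows from (3) and (4).

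For densities, $4h^2=\|\theta-\theta'\|^2$ and $e_{\mathcal P}\le h^2\|\log(p/p')\|_\infty$. Again $(\mathbb H_{\rm loc})$ holds.

In case (b), use $\psi(t)\le|t|^q$ and apply Corollary 3.2 in both orders, with $n_0=m=\lfloor\varepsilon n\rfloor$. By (3), the remainders are $o(R_{\mathcal W}(n))$. Let $\varepsilon\to0$, using (3) once more. ∎

### 6.4 Proofs of Theorem 4.4 and Corollary 4.5

**Lemma 6.2.** *Let $\delta>0$. Suppose that for every $u\ge\delta$, each ball of radius $2u$ contains at most $e^D$ points of any $u$-separated subset of $\Theta$. Let $\check\theta$ be the least squares estimator over a maximal $\delta$-separated subset $\mathcal N$ of $\Theta$, based on $m$ observations. For $j\ge2$, let $E_j$ be the event that some $a\in\mathcal N$ with $2^{j-1}\delta\le\|a-\theta\|<2^j\delta$ fits the data at least as well as the point of $\mathcal N$ nearest to $\theta$.*

*(i) In white noise, $\mathbb P_\theta(E_j)\le\exp(jD-4^{j-1}m\delta^2/32)$.*

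*(ii) If $\delta\le1$, then $\mathbb P_\theta(E_j)\le e^{jD}(1+4^{j-1}\delta^2/24)^{-m/2}$, both in white noise and on a Gaussian design.*

*In particular, if the hypothesis holds for all $u>0$ and $D\ge1$, then $R_{\mathcal W}(m)\le LD/m$.*

*Proof.* The part of $\Theta$ in a ball of radius $2u$ is covered by $e^D$ balls of radius $u$. By iteration, a ball of radius $2^j\delta$ contains at most $e^{jD}$ points of $\mathcal N$.

Let $a_0$ be the point of $\mathcal N$ nearest to $\theta$, so that $u_0=\|a_0-\theta\|\le\delta$. Let $u=\|a-\theta\|\ge2\delta$. Then $u^2-u_0^2\ge3u^2/4$ and $\|a-a_0\|\le3u/2$.

In white noise, $a$ beats $a_0$ with probability at most
$$\exp\Big(-\frac{m(u^2-u_0^2)^2}{8\|a-a_0\|^2}\Big)\le e^{-mu^2/32}\le(1+u^2/24)^{-m/2}.$$

On a Gaussian design, the difference of the squared residuals for one observation is $AB$, where $A=X(a_0-a)$ and $B=2\epsilon+X(2\theta-a-a_0)$. Put $\gamma=\mathbb E[AB]=u^2-u_0^2$. Direct computation gives
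$$\mathbb EA^2\,\mathbb EB^2-\gamma^2\le4\|a-a_0\|^2+4u^2u_0^2\le13u^2.$$
For $\lambda=1/20$, the Laplace transform of a product of two jointly Gaussian variables is
$$\mathbb Ee^{-\lambda AB}=\big[1+2\lambda\gamma-\lambda^2(\mathbb EA^2\,\mathbb EB^2-\gamma^2)\big]^{-1/2}\le(1+u^2/24)^{-1/2}.$$
Markov's inequality and a union bound prove (i) and (ii).

Whenever these bounds are summable, only finitely many points beat $a_0$ almost surely, so $\check\theta$ exists. For the last assertion, take $\delta^2=LD/m$ in (i) and sum over $j$. ∎

*Proof of Theorem 4.4.* Write $R=R_{\mathcal W}(n)$. Set
$$m=\lceil nR^{1/7}\rceil\le n/4,\qquad\delta^2=16R_{\mathcal W}(m).$$
By (3), $\delta^2\le16(n/m)R\le16R^{6/7}$.

**Entropy.** With $m$ observations of $\mathcal W$, a minimax estimator identifies an element of a $\delta$-separated set with probability at least $3/4$. If this set lies in a ball of radius $2\delta$, the mutual information is at most $2m\delta^2$. By Fano's inequality, the logarithm of its size is at most
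$$D=3m\delta^2+1.\tag{6}$$
Contracting towards the centre of the star extends this bound to every scale $u\ge\delta$. Lemma 6.2 therefore applies.

**Preliminary estimator.** We claim that, in both models, some estimator based on $m$ observations satisfies
$$\sup_\theta\mathbb E_\theta\|\check\theta-\theta\|^3\le L\delta^3.\tag{7}$$
By (4), either $\mathrm{diam}(\Theta)\le L\delta$, or $m\delta^2\ge c_1$ for a universal $c_1>0$. In the first case a constant estimator works.

In the second case, fix $c_0\le1$ with $1/(2c_0^2)\ge3+4/c_1$. We have $\delta\le c_0$ when $R$ is small enough. By concavity of the logarithm, for all $j$ larger than a universal $j_0$,
$$\log(1+4^{j-1}\delta^2/24)\ge\frac{\delta^2}{c_0^2}\log(1+4^{j-1}c_0^2/24)\ge\frac{j\delta^2}{c_0^2}.$$
Lemma 6.2(ii) and (6) give $\mathbb P_\theta(E_j)\le e^{-3j}$ for these $j$. As $\sum_j8^je^{-3j}<\infty$, claim (7) follows.

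**Transfer.** On a Gaussian design, $\int|\theta-a|^3d\mu\le2\|\theta-a\|^3$. Apply Corollary 3.2 in both orders, with $n_0=m$ and the estimator in (7):
$$R_{\rm reg}(n)\le R_{\mathcal W}(n-2m)+L(n/m)^{5/2}R^{3/2},$$
$$R_{\mathcal W}(n+2m)\le R_{\rm reg}(n)+L(n/m)^{5/2}R^{3/2}.$$
By (3), $|R_{\mathcal W}(n\pm2m)/R-1|\le Lm/n\le L(R^{1/7}+1/n)$. Finally, $(n/m)^{5/2}R^{1/2}\le R^{1/7}$. ∎

*Proof of Corollary 4.5.* The set $\Theta$ is invariant under scaling, so $R_{\mathcal W}(s)=\kappa(\Sigma)/s$. Lemma 6.2 gives $\kappa(\Sigma)\le LD(\Sigma)$.

The argument leading to (6), together with scale invariance, gives $D(\Sigma)\le48\kappa(\Sigma)+1$. Since $\Theta$ contains a line, $D(\Sigma)\ge\log5$ and $\kappa(\Sigma)\ge1$. This proves the lower bound on $\kappa(\Sigma)$. Theorem 4.4 completes the proof. ∎

### 6.5 Proof of Theorem 4.6

For a positive semidefinite matrix $S$, write $d_S^2(\theta,\theta')=(\theta-\theta')^*S(\theta-\theta')$. Let $R_S(n)$ be the white noise minimax risk over $\Theta$ for this distance. Let $\widehat\Sigma=\mathbf X^*\mathbf X/n$, where $\mathbf X$ is the design matrix. Call $S$ *compatible* with $\mathbf X$ if
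$$(1-\eta)d_S^2\le d_{\widehat\Sigma}^2\le(1+\eta)d_S^2\quad\text{on }\Theta\times\Theta .$$

For an $n\times s$ standard Gaussian matrix divided by $\sqrt n$, all singular values lie within $\sqrt{s/n}+t$ of $1$, except with probability at most $2e^{-nt^2/2}$ [6]. A union bound over the supports of size $\min(2k,p)$ shows that the true $\Sigma$ is compatible, except with probability at most $2e^{-c\eta^2n}$.

**Stability of the white noise risk.** We first show that, if $\Sigma$ is compatible,
$$R_{\widehat\Sigma}(n)\le(1+L\eta^{1/3})R_\Sigma(n).\tag{8}$$

Divide both distances by $\sqrt J$ and multiply all sample sizes by $J$. This leaves the two white noise models unchanged, up to a common scaling of the losses. Compute both defects relative to $d=d_{\widehat\Sigma}/\sqrt J$. By Lemma 6.1 and compatibility, their sum is at most $L(\eta d^2+d^3)$. Since $\Theta$ is bounded, this is at most $2L\eta d^2$ for large $J$.

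Apply Proposition 2.3 with $n_0=m$. Recall that a Bayes risk is half the mean squared distance between $\theta$ and a posterior draw. It follows that $\bar e$ is at most $L\eta$ times the Bayes risk after the $n_0$ initial observations. It also follows that replacing $d_\Sigma$ by $d_{\widehat\Sigma}$ in the loss multiplies a Bayes risk by at most $1+\eta$.

Take suprema over priors and return to the original scale. For $m\le n$ any positive multiple of $1/J$,
$$R_{\widehat\Sigma}(n+2m)\le(1+\eta)R_\Sigma(n)+L\eta\frac nmR_{\widehat\Sigma}(m).$$
By (3),
$$R_{\widehat\Sigma}(n)\Big[(1+2m/n)^{-1}-L\eta(n/m)^2\Big]\le(1+\eta)R_\Sigma(n).$$
Taking $m$ of order $\eta^{1/3}n$ proves (8).

**Construction of the estimator.** Conditionally on $\mathbf X$, the data form the white noise model for $\widehat\Sigma$. For $a$ in the convex hull of $\Theta$, define
$$\ell_{\mathbf X}(\theta,a)=\sup\{d_S^2(a,\theta):S\text{ compatible with }\mathbf X\}.$$
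This loss does not involve $\Sigma$. It is the square of a finite seminorm on the span of $\Theta-\Theta$, so it is convex and continuous.

Fix a prior. Let $\bar\theta$ be the posterior mean, and let $\mathbb E'$ denote expectation over two independent posterior draws $\theta',\theta''$. For every compatible $S$,
$$\begin{aligned}d_S^2(\bar\theta,\theta)&=\mathbb E'd_S^2(\theta',\theta)-\tfrac12\mathbb E'd_S^2(\theta',\theta'')\\&\le\frac{\mathbb E'd_{\widehat\Sigma}^2(\theta',\theta)}{1-\eta}-\frac{\mathbb E'd_{\widehat\Sigma}^2(\theta',\theta'')}{2(1+\eta)} .\end{aligned}$$
The last expression does not depend on $S$. Both numerators have expectation $2M$, where $M\le R_{\widehat\Sigma}(n)$ is the Bayes risk for $d^2_{\widehat\Sigma}$. The Bayes risk for $\ell_{\mathbf X}$ is therefore at most $(1+L\eta)R_{\widehat\Sigma}(n)$.

Lemma 2.1 provides an estimator $\widetilde\theta$, with values in the convex hull of $\Theta$, whose conditional risk satisfies this bound at every $\theta$. By density and the compactness of $\Theta$, we may take it in a fixed countable family of functions of the responses, at the cost of a further factor $1+\eta$. Choosing the first suitable member makes $\widetilde\theta$ measurable in $\mathbf X$.

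When $\Sigma$ is compatible, $d_\Sigma^2(\widetilde\theta,\theta)\le\ell_{\mathbf X}(\theta,\widetilde\theta)$ and (8) applies. Otherwise $d_\Sigma(\widetilde\theta,\theta)\le\mathrm{diam}(\Theta)$. Integrating over $\mathbf X$ proves the theorem. ∎

## Appendix

*Proof of Lemma 2.1.* Fix $\theta_0\in\Theta$, a finite set $F\subset\Theta$ containing $\theta_0$, and $\varepsilon>0$. Consider the vectors of $\mathbb R^F$ that dominate the risk of some estimator. They form a convex set, which is closed under increasing coordinates.

If this set did not contain $b+\varepsilon$, a separating hyperplane would give a prior on $F$ with Bayes risk at least $\int b\,d\pi+\varepsilon$. This contradicts the hypothesis. Hence the set $\mathcal K(F,\varepsilon)$ of estimators with risk at most $b+\varepsilon$ on $F$ is nonempty.

The set $\mathcal K(F,\varepsilon)$ is convex and bounded in $L^2(\mathbb P_{\theta_0})$. It is closed there, by mutual absolute continuity and Fatou's lemma along almost surely convergent subsequences. It is therefore weakly compact. These sets have the finite intersection property, so they have a common element. ∎

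*Proof of Lemma 2.2.* For a positive random variable $g$, write $\mathrm{Ent}(g^2)=\mathbb E[g^2\log g^2]-\mathbb E[g^2]\log\mathbb E[g^2]$. We prove that
$$|\mathrm{Ent}(g^2)-2\,\mathrm{Var}(g)|\le L\,\mathbb E\big[(g-g')^2|\log(g/g')|\big],\tag{9}$$
where $g'$ is an independent copy of $g$.

By homogeneity, assume $\mathbb Eg=1$. Put $u=g-1$ and $v=\mathbb Eu^2$. The function
$$\varphi(g)=g^2\log g^2-2u-3u^2$$
is $O(|u|^3)$ near $1$, bounded near $0$, and $O(g^2\log g)$ at infinity. Thus $|\varphi(g)|\le Lu^2|\log g|$. We have
$$\mathrm{Ent}(g^2)-2v=\mathbb E\varphi(g)-\big[(1+v)\log(1+v)-v\big].$$
The bracket lies between $0$ and $v\log(1+v)$. By Jensen's inequality,
$$v\log(1+v)\le\mathbb E[u^2\log(1+u^2)]\le2\,\mathbb E[u^2|\log g|].$$
The left-hand side of (9) is therefore at most $L\,\mathbb E[(g-1)^2|\log g|]$.

The map $t\mapsto(g-t)^2|\log(g/t)|$ is convex on $(0,\infty)$. A second use of Jensen's inequality, with $\mathbb Eg'=1$, gives (9).

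Apply (9) to $g=\sqrt{p_\theta(x)}$ and integrate in $x$. The entropy integrates to $I(\theta;U)$, and $2\,\mathrm{Var}(g)$ integrates to $\mathbb Eh^2(\theta,\theta')$. The definition (2) of the defect concludes the proof. ∎
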